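\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ub}{\overline{U}}
\newcommand{\Vb}{\overline{V}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\cf}{\mathsf{c}}
\newcommand{\ef}{\mathsf{e}}
\newcommand{\jet}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dv}{\operatorname{div}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\title{Non-uniqueness for steady and self-similar inviscid flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the steady and self-similar solution of the 2-d isentropic Euler equations in which
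two shocks and two contact discontinuities meet at the tip of a wedge of gas at rest.
Numerical calculations of Elling suggested that its Cauchy problem has a second, unsteady solution.
We prove that at sufficiently high Mach number there are infinitely many.
They are piecewise $C^1$ and have the same four discontinuities.
The tip can be made to follow any sufficiently small path along the axis in a Gevrey class.
\end{abstract}

\section{Introduction}

The 2-d isentropic Euler equations for density $\rho$ and velocity $\vec v$ are
\begin{equation}\label{eq:euler}
 \rho_t+\dv(\rho\vec v)=0,\qquad (\rho\vec v)_t+\dv(\rho\vec v\otimes\vec v)+\nabla p(\rho)=0 .
\end{equation}
We assume that the pressure is real analytic, with $p'>0$ and $p''\geq0$. This includes
$p=\rho^\gamma$ for $\gamma\geq1$. An \emph{entropy solution} is a bounded weak solution that satisfies
the local energy inequality.

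Figure \ref{fig:wedge} shows an entropy solution $\Ub$ that is steady and constant along rays.
A uniform horizontal stream of density $\rho_0$ is turned through the angles $\pm\omega$ by two shocks.
It then slides, with density $\rho_1$ and Mach number $M$, along a wedge of gas at rest which also has density $\rho_1$.
There is one such flow for all $\rho_1>\rho_0$ and $M>1$, and $0<\omega<\pi/2$.

\begin{figure}[h]
\centering
\begin{tikzpicture}[scale=0.9]
 \draw[very thick] (3,1.9) node[right]{shock} -- (0,0) -- (3,-1.9);
 \draw[dashed] (4,0.9) node[right]{contact} -- (0,0) -- (4,-0.9);
 \draw[->] (-2,0) -- (-0.8,0); \node at (-1.4,0.35) {$\rho_0$};
 \draw[->] (2,0.8) -- (2.9,1.0); \node at (3.2,1.3) {$\rho_1$};
 \draw[->] (2,-0.8) -- (2.9,-1.0);
 \node at (3.1,0) {$\rho_1,\ \vec v=0$};
\end{tikzpicture}
\caption{The steady and self-similar solution $\Ub$.}\label{fig:wedge}
\end{figure}

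Elling \cite{elling06} used $\Ub$ as initial data in numerical calculations and found a second solution, which is unsteady.
He later connected such behaviour with the carbuncle phenomenon \cite{elling09}.
The example motivated the classification of steady and self-similar flows by Elling and Roberts \cite{ER}
(see also \cite{roberts}), who ask which of these flows have a second solution and why.
To our knowledge a second piecewise smooth solution has not been constructed for any of them.
Other numerical evidence of non-uniqueness is given in \cite{BJL}.

Convex integration has shown that entropy solutions are not unique \cite{DS}, even when the data are a planar
jump \cite{CDK}, or a planar contact discontinuity \cite{KS,horimoto}.
Those solutions are built from oscillations on all scales. They leave open whether uniqueness can fail among flows made of
finitely many shocks and contacts. For a single discontinuity the known results point the other way.
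The shocks of $\Ub$ are uniformly stable in the sense of Majda \cite{majda}. For $M^2>8$ its contacts are
linearly \cite{miles} and nonlinearly \cite{CS} stable.

Our main result is that uniqueness fails all the same.

\begin{theorem}\label{th:main}
Assume that
\begin{equation}\label{eq:mach}
 M^2>8\qquad\text{and}\qquad M^2\geq1+\frac{\rho_1}{3\rho_0}.
\end{equation}
Then there is an $s>1$ with the following property. Let $T_*>0$, and let $X:\R\to\R$ be a function of Gevrey class $s$
with compact support in $]0,\infty[$. For every sufficiently small $\epsilon$, \eqref{eq:euler} has an entropy solution on
$[0,T_*]\times\R^2$ with initial data $\Ub$ such that:
\begin{enumerate}
\item at time $t$ its discontinuities are two shocks and two contacts, which are $C^2$ curves that meet in the point $(\epsilon X(t),0)$;
\item in each of the four regions between them it is $C^1$ up to the boundary, and the density is bounded away from zero.
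\end{enumerate}
\end{theorem}

Since $s>1$, there is an infinite-dimensional space of such $X$. Hence the Cauchy problem with piecewise constant,
self-similar data can have a continuum of entropy solutions that are piecewise $C^1$, in particular locally BV.
Our solutions are not self-similar, and we do not claim that they are the ones computed in \cite{elling06}.
Nothing is proved here when \eqref{eq:mach} fails.

The cause of non-uniqueness is easy to describe. At most interaction points some fronts come in from upstream,
and they fix the position of the point. Here all four fronts go out. The jump conditions at the tip can be satisfied for
any nearby pressure and any small tip velocity. The gas in the wedge determines the pressure, but nothing determines the velocity.

The difficulty is to solve the equations for a given tip path. Contacts are only weakly stable, so estimates lose
derivatives, and near the tip waves are reflected between the fronts on all scales.
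We use Newton's method with holomorphic approximations on shrinking domains, as in Moser \cite{moser}.
Where a holomorphic function is large compared with a weight $e^\Phi$, it behaves like an exponential
with frequency $2\partial\Phi$, an idea familiar from Sj\"ostrand's work \cite{sjostrand}.
The linear estimate is thereby reduced to conditions on symbols. These conditions persist for slightly complex coefficients,
as in the theory of weakly hyperbolic equations \cite{BS,bronshtein}.
Near the tip we twist the weight so that it performs a complex scaling \cite{AC}.
Then the corner problem needs to be understood only for \emph{real} growth rates, where there is an energy identity.

Sections \ref{sec:coord}--\ref{sec:taylor} set up the problem and treat the tip.
Sections \ref{sec:symbol}--\ref{sec:solve} contain the linear theory, and Section \ref{sec:newton} the iteration.

\section{Change of variables}\label{sec:coord}

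Choose units so that $\rho_1=1$ and $p'(1)=1$, and let $R=1/\rho_0$.
Behind the shock the velocity has normal component $M_n\in{]0,1[}$ and tangential component $M_t>0$.
By the Rankine--Hugoniot conditions and convexity of $p$,
\begin{equation}\label{eq:chord}
 M_n^2R=\frac{p(1)-p(\rho_0)}{1-\rho_0}\leq1 .
\end{equation}
We look for solutions that are symmetric about the $x$-axis, unperturbed ahead of the shocks, and irrotational in the wedge.
So we work in $y\geq0$. The \emph{inner} region lies between axis and contact, and the \emph{outer} region between contact and shock.

Let $\vec e=(\cos\omega,\sin\omega)$, $\vec n=(-\sin\omega,\cos\omega)$ and $\chi(r)=(1+r+r^2/2)e^{-r}$.
Let the tip be at $(X(t),0)$. We parametrize the two regions by $r>0$ and $\eta\in[0,1]$:
\begin{align*}
 \vec x&=(X\chi,0)+r(\cos\omega\eta,\sin\omega\eta)+r\eta H\vec n &&\text{(inner)},\\
 \vec x&=(X\chi,0)+r\vec e+r\big((1-\eta)H+\eta(M_n/M_t+G)\big)\vec n &&\text{(outer)}.
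\end{align*}
The functions $H(t,r)$ and $G(t,r)$ are unknown.

In the inner region the velocity is $\nabla\phi$, where $\phi=b(t)\chi(r)+r\varphi$. The density is given by Bernoulli's law
$\phi_t+\frac12|\nabla\phi|^2+\int_1^\rho p'(s)s^{-1}ds=0$, with $\phi_t$ taken at fixed $\vec x$.
In the outer region we write $\vec v=\vec x_t+u\vec x_r+w\vec x_\eta/r$. The material derivative $D$ is then given by
$rD=r\partial_t+u\,r\partial_r+w\partial_\eta$. The unknowns are $b$ and
\[ V=(\varphi,\rho,u,w,H,G),\qquad w|_{\eta=0}=0 . \]
The steady solution is $\Vb=(0,1,M,-M\eta,0,0)$. The \emph{interior equations} are $r$ times the continuity equation
in the inner region and, with $J=\det(\vec x_r,\vec x_\eta)$,
\[ J^{-1}rD(\rho J)+\rho(ru_r+w_\eta)=0,\qquad rD\vec v+\rho^{-1}r\nabla p=0 \]
in the outer region. There are six \emph{boundary equations}. On the axis $\phi_y=0$. The contact moves with the inner gas, and
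the two densities agree on it. At the shock the three Rankine--Hugoniot conditions hold.
(The contact moves with the outer gas because $w|_{\eta=0}=0$.)

These equations involve $V$ only through $r\partial_t$, $r\partial_r$ and $\partial_\eta$.
They are of second order in $\varphi,H,G$ and of first order in $\rho,u,w$. The derivative $u_\eta$ occurs only in
$wu_\eta=(w/\eta)(\eta u_\eta)$.

For fixed $(t,r)$ we regard $V$ as an element of a Banach space of functions of $\eta$. We do the same with the residual
$f=(f_{\rm int},f_{\rm bdry})$. For $\Lambda\geq1$ let $|g|_{C^k_\Lambda}=\sum_{j\leq k}\Lambda^{-j}\sup|\partial_\eta^jg|$ and
\begin{align*}
 |V|_\Lambda&=\Lambda|\varphi|_{C^3_\Lambda}+|(\rho,w)|_{C^2_\Lambda}+|u|_{C^1_\Lambda}
   +\Lambda^{-1}|\eta u_\eta|_{C^1_\Lambda}+\Lambda|(H,G)|,\\
 |f|_\Lambda&=\Lambda^{-1}|f_{\rm int}|_{C^1_\Lambda}+|f_{\rm bdry}| .
\end{align*}
Later $t$ and $\zeta=\log r$ will be complex, so that $r$ lies on the Riemann surface of the logarithm. The variable $\eta$ is always real.

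\section{Real growth rates}\label{sec:energy}

Linearize at $\Vb$ with $X=0$, and consider perturbations proportional to $e^{\tau t}$.
In this section $p,\vec v,\phi$ denote perturbations, defined on the unperturbed sectors. They satisfy
\begin{align}
 &(\tau+M\vec e\cdot\nabla)p+\dv\vec v=0,\quad(\tau+M\vec e\cdot\nabla)\vec v+\nabla p=0&&\text{(outer)},\label{eq:out}\\
 &\Delta\phi=\tau^2\phi,\quad\text{with $\phi_y=0$ on the axis}&&\text{(inner)},\label{eq:in}\\
 &\vec v\cdot\vec n=(\tau+M\partial_r)h,\quad\vec n\cdot\nabla\phi=\tau h,\quad p=-\theta\tau\phi&&\text{(contact)}.\label{eq:contact}
\end{align}
Here $h=rH$ and $\theta=1$. For a later homotopy we allow all $\theta\in[0,1]$.

On the shock let $z$ be arc length and let $g$, a constant multiple of $rG$, be the downstream displacement.
Let $v_n$ and $v_z$ be the normal and tangential components of $\vec v$.
The mass flux $j$ through a shock satisfies $j^2=-[p]/[1/\rho]$, and the velocity jumps by $-[p]/j$ times the normal.
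Linearizing these relations gives
\begin{equation}\label{eq:shock}
 v_n=-\frac{1+M_n^2}{2M_n}p,\quad v_z=(R-1)M_ng_z,\quad \tau g+M_tg_z=-\frac{R(1-M_n^2)}{2M_n(R-1)}p .
\end{equation}
Since the tip is held fixed, $h(0)=g(0)=0$.

\begin{lemma}\label{lem:energy}
There is a $\delta_*\in{]0,\frac14]}$ with the following property. Let $k(r)\geq0$ be nonincreasing.
Suppose that $\tau=0$, or $|\arg\tau|\leq\delta_*$, or $\delta_*|k'|\geq|\tau|k$.
Let $Q=(p,\vec v)$ satisfy \eqref{eq:shock}, and \eqref{eq:out} with right-hand side $f$. Then
\[ \iint\big(2k\Re\tau+(M-1)|k'|\big)|Q|^2\leq2\Re\int_{\rm contact}k\bar p\,\vec v\cdot\vec n+2\iint k|Q||f|, \]
provided the boundary terms at $r=0$ and $r=\infty$ vanish.
\end{lemma}
\begin{proof}
Let $\vec J=M|Q|^2\vec e+2\Re(\bar p\vec v)$. Then $2\Re\tau|Q|^2+\dv\vec J=2\Re(\bar Q\cdot f)$ and
$\vec J\cdot\vec e\geq(M-1)|Q|^2$. So it is enough to show that the weighted flux entering through the shock is nonpositive.
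With $\|\cdot\|$ the norm of $L^2(k\,dz)$, that flux is
\[ -\frac{(1-M_n^2)(3+M_n^2)}{4M_n}\|p\|^2+M_n\|v_z\|^2 . \]
We have $2\Re\int k\bar gg_z=\int|k_z||g|^2$. For $\tau\geq0$ this gives
$\|\tau g+M_tg_z\|^2\geq\tau^2\|g\|^2+M_t^2\|g_z\|^2$. If $\delta_*|k'|\geq|\tau|k$, it gives $|\tau|\|g\|\leq C\delta_*\|g_z\|$.
Hence $\|\tau g+M_tg_z\|\geq(1-C\delta_*)M_t\|g_z\|$ in all three cases, and
\[ \|v_z\|\leq(1+C\delta_*)\frac{R(1-M_n^2)}{2M_t}\|p\| . \]
Thus we need $M_n^2R^2(1-M_n^2)<(3+M_n^2)M_t^2$. By \eqref{eq:chord} the left-hand side is less than $R$.
The right-hand side exceeds $3(M^2-1)$, which is at least $R$ by \eqref{eq:mach}.
\end{proof}

In the next lemma $p,\vec v,\nabla\phi$ are locally Lipschitz on the closed sectors, away from the origin.

\begin{lemma}\label{lem:tip}
(a) Let $\tau=0$. A locally bounded solution of \eqref{eq:out}, \eqref{eq:contact} and \eqref{eq:shock} has $p,\vec v,h,g=0$.

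(b) Let $\tau=1$ and $\theta\in[0,1]$. There is a $\delta_0>0$, independent of $\theta$, so that every solution of
\eqref{eq:out}--\eqref{eq:shock} with $p,\vec v,\phi,\nabla\phi,h_r,g_z=O(e^{\delta_0r})$ vanishes.
\end{lemma}
\begin{proof}
(a) Here $p=0$ on the contact. Use Lemma \ref{lem:energy} with $k=(r_0-r)_+$ for arbitrary $r_0$.

(b) We may assume that the solution is real. Let $k=e^{-4\delta_0r}$ and $\mathcal E=\iint k(|\nabla\phi|^2+\phi^2)$.
Single integrals are taken over the contact, and $\phi_n=\vec n\cdot\nabla\phi$.
Multiplying \eqref{eq:in} by $k\phi$ gives $\int k\phi\phi_n\geq(1-C\delta_0)\mathcal E$.
The field
\[ (\vec e\cdot\nabla\phi)\nabla\phi-\tfrac12(|\nabla\phi|^2+\phi^2)\vec e \]
is divergence free. Its outward flux is $\phi_r\phi_n$ on the contact and is nonnegative on the axis.
Hence $\int k\phi_r\phi_n\leq C\delta_0\mathcal E$.
Now use \eqref{eq:contact} and integrate by parts. Because $h(0)=0$,
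\[ \int kp\,\vec v\cdot\vec n=-\theta\Big((1+4\delta_0M)\int k\phi\phi_n-M\int k\phi_r\phi_n\Big)\leq0 \]
for small $\delta_0$. Lemma \ref{lem:energy} yields $p=0$ and $\vec v=0$. Then $g=h=0$, so $\phi_n=0$ and $\mathcal E=0$.
\end{proof}

\section{Expansion at the tip}\label{sec:taylor}

We now solve the nonlinear equations to first order at the tip, for given small $X(t)$ and $b(t)$.

At order zero the inner velocity is $(X',0)$, and Bernoulli's law gives the density from $b'$.
The outer state is the one behind an oblique shock that is steady in the frame of the tip and has this downstream density.
The contact is parallel to the deflected stream.

At order one there are ten unknowns. They are the coefficients of $(x-X)^2$ and $y^2$ in $\phi$, the six first derivatives of the outer state,
and the two curvatures. There are ten linear equations: the four differential equations at the tip, and the tangential
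derivatives of the three conditions on each front. Their right-hand sides are linear in $X''$ and $b''$.
At $\Vb$ the homogeneous system is \eqref{eq:out}--\eqref{eq:shock} with $\tau=0$. Its solution has $\phi=0$ because
$\sin2\omega\neq0$, and the other components vanish by Lemma \ref{lem:tip}(a). So the system is uniquely solvable near $\Vb$.

In our coordinates the result is $V_0+rV_1+O(r^2)$. Here $V_0$ is an analytic function of $(X',b',\eta)$, and
$V_1$ is an analytic function of $(X',b',X'',b'',\eta)$. We put
\[ V=\Vb+e^{-r}\big((1+r)(V_0-\Vb)+rV_1\big)+W,\qquad Y=(b,W), \]
and write $\F(X,Y)$ for the residual of the equations. Then $\F(0,0)=0$, and $\F=O(r^2)$ when $W=0$.
Our task is to solve $\F(X,Y)=0$ for $Y$.

Fix $\beta$ with $1<\beta<\min(2,\pi/\omega-1)$. Let $\hat r=\min(1,|r|)$ and $\ef(r)=(1+|r|)^6|e^{-r}|$. At each point $(t,r)$ define
\[ \jet X=\ef(r)\sum_{j\leq5}|X^{(j)}|,\qquad
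   \jet Y=\jet b+\hat r^{-\beta}(1+|r|)^2\sum_{i+j\leq3}|\partial_t^i\partial_\zeta^jW|_1 . \]
The value of $\F$ at $(t,r)$ is a holomorphic function of the derivatives listed here.
It satisfies $|\F|_1\leq C\hat r^\beta$ on a ball $\jet X+\jet Y\leq c$ that does not depend on $r$.
So on a smaller ball Cauchy's estimates give
\begin{equation}\label{eq:F}
\begin{aligned}
 |\F(X+\dot X,Y)-\F(X,Y)|_1&\leq C\hat r^\beta\jet{\dot X},\\
 |\F(X,Y+\dot Y)-\F(X,Y)-\Lc\dot Y|_1&\leq C\hat r^\beta\jet{\dot Y}^2 .
\end{aligned}
\end{equation}
Dots denote increments, and $\Lc=\partial_Y\F(X,Y)$. We write $\Lc\dot Y=\Lc^b\dot b+\Lc^W\dot W$.
For $j\geq1$ the derivative $b^{(j)}$ enters $\F$ only with a factor $r^{j-1}$. Therefore
\begin{equation}\label{eq:Lb}
 |\Lc^b\dot b|_1\leq C\ef(r)\sum_{j=0}^4\hat r^{\max(\beta,j-1)}|\dot b^{(j)}| .
\end{equation}

Let $\Lc_1$ be the operator $\Lc$ at $X=Y=0$. Let $\Lc_\theta$ be the operator obtained in the same way from the linear problem with parameter
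$\theta$ in \eqref{eq:contact}, using the tip expansion of that problem. It depends continuously on $\theta$ and satisfies \eqref{eq:Lb}.

\section{Large frequencies}\label{sec:symbol}

Fix a point $(t,r)$. In $\Lc^W$ replace $r\partial_t$ and $r\partial_r$, where they act on $\dot W$, by complex numbers $\sigma$ and $a$.
The result $\Kc(\sigma,a)$ is a boundary value problem for ordinary differential equations in $\eta$.
Its principal part depends on $\vec x_t$, $\vec x_r$, $\vec x_\eta/r$, the densities, the velocities and $w/\eta$.
We denote this list of coefficients by $\cf(\eta)$.

\begin{definition}
Let $\Lambda=|\sigma|+|a|$ and $0<\nu\leq\frac12$. For a large constant $K$, we call $(\sigma,a)$ \emph{$\nu$-good} if one of the following holds:
\begin{itemize}
\item[(G1)] $\Re\sigma\geq K|\Re a|$ and $\Re\sigma\geq\nu\Lambda$;
\item[(G2)] $|\Im a|\geq K|\sigma|$, $|\Re a|\leq6|\Im a|$, and $\Re(\sigma+Ka)$ and $\Re(K\sigma+a)$ are both $\geq\nu\Lambda$.
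\end{itemize}
\end{definition}

\begin{lemma}\label{lem:symbol}
There are $K,N,\epsilon_1>0$ with the following property. Suppose $\jet X+\jet Y\leq\epsilon_1$ and $|\Im\cf|\leq\epsilon_1\nu$.
If $(\sigma,a)$ is $\nu$-good and $\Lambda\geq\nu^{-N}$, then
\[ |\dot W|_\Lambda\leq\nu^{-N}|\Kc(\sigma,a)\dot W|_\Lambda . \]
The same holds for $\Lc_\theta$, $\theta\in[0,1]$, if we also require $|\arg\sigma|\leq1/K$ in (G1).
\end{lemma}
\begin{proof}
1. \emph{Frozen problems.} Keep only the principal part and freeze its coefficients at some $\eta_0$.
Take as unknowns $\dot H$, $\dot G$ and the perturbations of $p$, $\vec v$ and $\phi/r$ at a fixed point of space.
Then $\dot H$ and $\dot G$ occur only in the boundary conditions.
The interior equations become the Euler equations and the wave equation, linearized at constant states.

A mode $e^{\varsigma\eta}$ corresponds to the covector $\xi=\sigma\,dt+a\,dr+\varsigma r\,d\eta$.
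Let $\vec\xi$ be its spatial part and $\ell=\xi(D)$. The acoustic roots $\varsigma$ solve
$q(\xi):=\ell^2-p'(\rho)\vec\xi\cdot\vec\xi=0$. They are $O(\Lambda)$, since $q(d\eta)\neq0$.
In the outer region there is also the root of $\ell=\sigma+ua+w\varsigma=0$, except at the contact.
There $w=0$, and we eliminate the tangential velocity by means of its own equation.

2. \emph{No root is imaginary.} Let $q_0$ be a real Lorentzian form. If $\Re\xi$ lies in a closed cone of timelike
covectors, then $|q_0(\xi)|\geq c|\Re\xi||\xi|$. For imaginary $\varsigma$ this applies in both regions under (G1), and in the
outer region under (G2), because $M>1$. In these cases $|\Re\xi|\geq c\nu\Lambda$.
The imaginary parts of the coefficients change $q$ only by $O(\epsilon_1\nu\Lambda^2)$, so $q\neq0$.
Under (G2) the inner roots are close to $\pm i\omega a$, so they are not imaginary either. Finally,
\begin{equation}\label{eq:damp}
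 \Re\frac{\sigma+ua}{-w/\eta}\geq c\nu\Lambda,
\end{equation}
which takes care of the root of $\ell$.

3. \emph{No nontrivial solution of a homogeneous frozen boundary problem decays away from the boundary.} Normalize $\Lambda=1$.

On the axis such a mode would have $\xi_y=0$. Under (G1) this is excluded by the estimate of step 2.
Under (G2) it is excluded because $\varsigma$ is close to $\pm i\omega a$.

For the two fronts consider (G1) first. If the claim failed for all $K$ and $\epsilon_1$, there would be a sequence of counterexamples in which
$\cf$ tends to its background value and
\begin{equation}\label{eq:seq}
 |\Re a|+|\Im\cf|=o(\Re\sigma).
\end{equation}
We may assume that $(\sigma,a)\to(\sigma_0,ik)$, with $k$ real and $\Re\sigma_0\geq0$.
By step 2, no root crosses the imaginary axis if we deform $\Re a$ and $\Im\cf$ to $0$ and then $\cf$ to its background value.
So the decaying subspaces converge to those of the background problem, extended continuously to $\Re\sigma_0=0$.

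At the shock this contradicts Majda's theorem \cite{majda} (see also \cite[Chapter 15]{BGS}).
It states that if $M_n^2(R-1)<1$, then for all $(\sigma_0,k)\neq0$ with $\Re\sigma_0\geq0$ the linearized jump conditions are injective on
pairs consisting of a front displacement and an element of that subspace. Its hypothesis holds by \eqref{eq:chord}.

At the contact the determinant of the background problem is, by \eqref{eq:out}--\eqref{eq:contact},
\[ \mathcal D=\ell_1^2\kappa_2+\theta\ell_2^2\kappa_1,\qquad\ell_1=\sigma_0+iMk,\quad\ell_2=\sigma_0,\quad\kappa_j^2=\ell_j^2+k^2, \]
with $\Re\kappa_j>0$ for $\Re\sigma_0>0$. Let $\theta=1$. If $k=0$, then $\mathcal D=2\sigma_0^3\neq0$. If $k\neq0$, we use
\[ \mathcal D\cdot(\ell_1^2\kappa_2-\ell_2^2\kappa_1)=(\ell_1^2-\ell_2^2)\big(\ell_1^2\ell_2^2+k^2(\ell_1^2+\ell_2^2)\big). \]
With $\sigma_0=ik(x-M/2)$, the right-hand side vanishes for $x=0$ and for $x^2=M^2/4+1\pm\sqrt{M^2+1}$.
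Since $M^2>8$, these five roots are real and simple. So at a zero of $\mathcal D$ the $\ell_j^2$ are nonpositive and do not both vanish.
Each $\kappa_j$ is nonnegative or imaginary, and they do not both vanish since $M\neq2$.
It follows that both $\kappa_j$ are imaginary and nonzero.

Near such a point the determinant of the perturbed problem is holomorphic in $(\sigma,a,\cf)$ and has a simple zero in $\sigma$.
Up to a constant factor it is real when $\sigma,a$ are imaginary and $\cf$ is real.
By the implicit function theorem its zero satisfies $|\Re\sigma|\leq C(|\Re a|+|\Im\cf|)$. This contradicts \eqref{eq:seq}.

For general $\theta$ the additional assumption gives $\sigma_0\geq0$, hence $\kappa_2>0$. If $\sigma_0=0$, then $\mathcal D=\ell_1^2\kappa_2\neq0$.
If $\sigma_0>0$, then $\Re(\ell_1/\kappa_1)>0$, so $\Re(\bar\ell_1\mathcal D/\kappa_1)>0$.

Under (G2) the quotients $\varsigma/a$ are simple roots. They depend holomorphically on $\sigma/a$, which is small, and on $\cf$.
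We may deform $(\sigma,a)$ within (G2) to a point with $\sigma=0$ and $\Re a>0$.
This shows that the decaying outer roots are the branches which occur above for $\sigma_0=0$.
The determinants are therefore close to nonzero values for large $K$.

4. \emph{Polynomial bounds.} Consider the distance of the roots from the imaginary axis, and the least singular value of
the boundary conditions on the decaying subspace and the front displacement.
By steps 2 and 3 these are positive, continuous, semialgebraic functions of the parameters.
For fixed $\nu$ the normalized parameters range over a compact set.
By the Tarski--Seidenberg theorem the minima are positive semialgebraic functions of $\nu$, hence bounded below by a power of $\nu$
\cite[Appendix A.2]{hormander}.
Variation of constants now proves the asserted estimate for each frozen problem, for functions of compact support on the line or half-line.
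The constant is a power of $\nu$. For outer points $\eta_0\geq\eta_*>0$ it is a power of $\nu\eta_*$.

5. \emph{Localization.} On the outer interval $[0,2\eta_*]$ we cut off and freeze at $\eta=0$, but keep the term $\eta w_\eta(0)\partial_\eta$
in the equation for the tangential velocity. Then
\[ B=\dot{\vec v}\cdot\vec x_r+\frac{a\dot p}{\rho(\sigma+ua)} \]
satisfies an equation $(d_0-\eta\partial_\eta)B=\tilde f$, where $\Re d_0\geq c\nu\Lambda$ by \eqref{eq:damp}. Here
\[ \Lambda^{-1}|\tilde f|_{C^1_\Lambda}\leq C|\Kc\dot W|_\Lambda+C\nu^{-1}\big(\eta_*+(\Lambda\eta_*)^{-1}\big)|\dot W|_\Lambda . \]
Integration from the right gives $\sup|B|\leq\sup|\tilde f|/\Re d_0$ and $\sup|B_\eta|\leq\sup|\tilde f_\eta|/(\Re d_0-1)$.
The equation then bounds $\eta B_\eta$. The remaining equations, together with those on the adjacent inner interval,
are the frozen contact problem with $B$ as a source. All constants are powers of $\nu$ that do not depend on $\eta_*$.
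So the terms with the factor $\eta_*$ can be absorbed if $\eta_*$ is a high power of $\nu$.

Elsewhere we cut off to intervals of length $\Lambda^{-1/2}$. Cutoffs, freezing and lower order terms cause errors
$O(\eta_*^{-2}\Lambda^{-1/2})|\dot W|_\Lambda$. They are absorbed if $\Lambda\geq\nu^{-N}$ with $N$ large.
Taking the maximum over all intervals completes the proof.
\end{proof}

\section{Weights}\label{sec:weights}

Write $t=t'+it''$ and $\vartheta=\Im\zeta=\arg r$. From now on all functions are $2\pi i$-periodic in $t$.
We choose constants in this order: $A=20K$; a small $\delta_1>0$, with $\delta_1\leq1/(2K)$ and $2A\delta_1\leq\delta_0$;
a much smaller $\iota>0$; and a large $P$. The parameters are
\[ \text{a small }\mu>0,\qquad\text{an integer }\lambda\geq\mu^{-P},\qquad T\in[2,3]. \]
Constants $C,c$ do not depend on the parameters unless we say so.

\subsection{Definition}

Let $\chi_0$ be a smooth even cutoff with compact support, equal to $1$ on $[-2,2]$, with $0\leq\chi_0\leq1$ and $|\chi_0'|\leq\frac14$.
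Let $r_*=\mu^{20/\iota}$ and
\begin{align*}
 E&=\sqrt{1+\mu^{-2}\sin^2(t''/2)}-1,& Se^{i\alpha}&=1-i\,dE/dt'',\\
 m&=(1+|r|/r_*)^{-\iota}(1+|r|)^{\iota-1},&\psi&=\vartheta+m\alpha\chi_0(\vartheta),\\
 d&=A|r|\sqrt{\sinh^2\psi+\delta_1^2m^2},&\Xi&=\mu^{-1}d-(\mu^{-1}-S)\mu^{10}\big(1-e^{-d/\mu^{10}}\big).
\end{align*}
Here $1\leq S\leq1/\mu$, $|\alpha|<\pi/2$ and $\cos\alpha=1/S$. With $\Xi_d=\partial\Xi/\partial d$,
\begin{equation}\label{eq:m}
 |r|m\leq\mu^{20},\qquad\Big|\frac{dm}{d\log|r|}\Big|\leq\iota m+\mu^{20},\qquad S\leq\Xi_d\leq\min(\mu^{-1},S+\mu^{-11}d).
\end{equation}
Our domain is $\Omega_T=\{\Theta<T\}$, where
\begin{equation}\label{eq:Theta}
 \Theta=t'+E+\Xi=t'+E+A\mu^{-1}|r||\sinh\vartheta|+O(\mu^9).
\end{equation}
For bounded $t'$ it is a neighbourhood of the real points of width about $\mu$, together with a spiral around $r=0$.
We set $\Theta(t,0)=t'+E$. The weight is
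\[ \Phi=F(\Theta),\qquad F(\Theta)=\lambda\Theta-\lambda^{1/2}\log(1-e^{\Theta-T}). \]
With $\partial_t,\partial_\zeta$ the Wirtinger derivatives, its frequencies are
\[ \sigma=2r\partial_t\Phi,\qquad a=2\partial_\zeta\Phi,\qquad\tau(t)=2\partial_t\Phi(t,0)=F'(\Theta(t,0))Se^{i\alpha}. \]
Near the tip $m\approx1$, so $d$ is smallest on the ray where $\tau r$ is real. This is the purpose of the term $m\alpha$ in $\psi$.
Finally let
\[ \Gamma=F'(\Theta)\Xi_d|r|,\qquad\Lambda=1+\Gamma\cosh\vartheta,\qquad\Lambda_0=1+|r|\cosh\vartheta . \]

\subsection{Properties}

\begin{lemma}\label{lem:good}
On $\Omega_T$, $|\sigma|+|a|$ is comparable to $\Lambda-1$, and $(\sigma,a)$ is $\nu$-good with
\[ \nu=c\big(\mu+m+\min(1,|\vartheta|)\big). \]
At points with $t''=0$, either (G2) holds, or (G1) holds with $|\arg\sigma|\leq1/K$.
\end{lemma}
\begin{proof}
The derivatives of $S$ and $\alpha$ are $O(\mu^{-2})$. So by \eqref{eq:m},
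\begin{align*}
 \sigma&=F'S|r|e^{i(\vartheta+\alpha)}+O(\mu^8\Gamma),\\
 \Re a&=A\Gamma\Big(\sqrt{\sinh^2\psi+\delta_1^2m^2}+O(\iota m+\mu^{20})\Big),\\
 \Im a&=-A\Gamma\psi_\vartheta\sinh\psi\cosh\psi\Big/\sqrt{\sinh^2\psi+\delta_1^2m^2},\qquad\tfrac12\leq\psi_\vartheta\leq\tfrac32 .
\end{align*}
Moreover $\cos(\vartheta+\alpha)\geq\max(m,1/S)-5|\psi|$. For $|\vartheta|\leq2$ this follows from $\vartheta+\alpha=\psi+(1-m)\alpha$
and concavity of the cosine on $[-\pi/2,\pi/2]$. For $|\vartheta|>2$ the right-hand side is less than $-1$.

Suppose $|\psi|\leq\delta_1m$. Then $|\vartheta|\leq2m$ and $d\leq C\mu^{20}$, so $\Xi_d\leq2S$. Hence
\[ \Re\sigma\geq\tfrac14\Gamma\max(m,\mu),\qquad|\Re a|\leq CA\Gamma(\delta_1m+\mu^{20}). \]
This gives (G1) for small $\delta_1$. If $t''=0$, then $\alpha=0$ and $|\arg\sigma|\leq2\delta_1$.

Suppose $|\psi|\geq\delta_1m$. Then $|\Im a|\geq\frac13A\Gamma\cosh\psi$ and $|\Re a|\leq2A\Gamma\cosh\psi$. For $\iota$ much smaller than $\delta_1$,
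\[ \Re\sigma\geq\Gamma(\mu/2-5|\psi|),\qquad\Re a\geq A\Gamma\big(\tfrac12|\sinh\psi|-C\mu^{20}\big). \]
So $\Re(\sigma+Ka)$ and $\Re(K\sigma+a)$ are at least $c\Gamma(\mu+|\sinh\psi|)$.
Since now $m+\min(1,|\vartheta|)\leq C\min(1,|\psi|)$, this gives (G2).
\end{proof}

\begin{lemma}\label{lem:slow}
(a) Let $\Lambda\geq2$ at a point of $\Omega_T$, and let $L=\min(\Lambda,\lambda)^{1/8}$.
The bidisc $|\Delta t|\leq L|r|/\Lambda$, $|\Delta\zeta|\leq L/\Lambda$ around this point lies in $\Omega_T$.
On it $\Phi$ differs from its linear Taylor polynomial by $O(1)$, and $\Lambda,\Lambda_0,|r|,|\tau|$ change by bounded factors.

(b) Let $\Theta(t,0)<T$, and let $|\tau r|\cosh\vartheta$ be bounded ($r=0$ is allowed). Then $(t,r)\in\Omega_T$ for small $\mu$, and as $\mu\to0$,
\begin{gather*}
 m\to1,\qquad\Lambda=1+|\tau r|\cosh\vartheta+o(1),\\
 \Phi(t+\Delta t,r)=\Phi(t,0)+\Re(\tau\Delta t)+|\tau|d+o(1)\qquad\text{for }|\tau\Delta t|\leq\lambda^{1/8}.
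\end{gather*}

(c) The quantity $\mathcal R=\ef(r)\Lambda_0^{20}(1+|\tau r|)^2e^{\Phi(t,0)-\Phi(t,r)}$ is bounded on $\Omega_T$.
If $\mu\to0$ and $\Lambda\to\infty$, then $\nu^{-N}\mathcal R\to0$.
\end{lemma}
\begin{proof}
We have $0\leq F''\leq2\lambda^{-1/2}F'^2$. So a change of $\Theta$ by $O(\lambda^{1/8}/F')$ keeps $\Theta$ below $T$.
Under such a change $F'$ changes by a factor $1+o(1)$, and $F$ is linear up to $o(1)$.
With $r_1=|r|\cosh\vartheta$, the real derivatives of $\Theta$ satisfy
\begin{gather*}
 |\nabla_t\Theta|\leq C\Xi_d,\qquad|\nabla_\zeta\Theta|\leq C\Xi_dr_1,\qquad|\nabla_t^2\Theta|\leq\mu^{-C},\\
 |\nabla_t\nabla_\zeta\Theta|\leq\mu^{-C}r_1,\qquad|\nabla_\zeta^2\Theta|\leq C\Xi_dr_1/m+\mu^{-C}r_1^2 .
\end{gather*}
On the bidisc $t$ and $d$ change by $O(L/\lambda)$, so $S$ and $\Xi_d$ change by $o(1)$.
The Taylor remainder is therefore at most $CL^2\big((\Lambda m)^{-1}+\mu^{-C}\lambda^{-1}+\lambda^{-1/2}\big)$.
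Since $|r|m$ increases with $|r|$, we have $\Lambda m\geq c\min(\Lambda,\lambda r_*)$. For large $P$, $\lambda r_*\geq\lambda^{1/2}$. This proves (a).

In (b), $|r|$ and $d$ are $O(1/|\tau|)$, and $|\tau|\geq\lambda$. So $m\to1$ and $\Xi_d=S+o(1)$, and the same bounds give the claim.

For (c), convexity of $F$ gives $\Phi(t,r)-\Phi(t,0)\geq|\tau|d\geq cm\Lambda_1$, where $\Lambda_1=|\tau|r_1$.
By (b), $\Lambda\to\infty$ implies $\Lambda_1\to\infty$.
If $|r|\leq r_*$, then $m,\nu\geq c$ and $\mathcal R\leq C(1+\Lambda_1)^{22}e^{-c\Lambda_1}$.
If $r_*\leq|r|\leq1$, then $m\geq c\mu^{20}$ and $\Lambda_1\geq\lambda^{1/2}$, so $\nu^{-N}\mathcal R\leq C\Lambda_1^{23}\exp(-c\Lambda_1^{1/2})$.
If $|r|\geq1$, then either $|\vartheta|\leq1$ and $\ef$ decays exponentially in $|r|$, or $d\geq cr_1$.
In both cases $\mathcal R\leq C|\tau|^2\exp(-c\mu^{20}|\tau|)$.
\end{proof}

\section{A priori estimate}\label{sec:apriori}

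Let $\varpi=e^\Phi|\tau r|^\beta\Lambda_0^{-20}$. We use the Banach spaces of holomorphic functions with norms
\[ \|\dot Y\|=\sup_{\Theta(t,0)<T}|\tau\dot b|e^{-\Phi(t,0)}+\sup_{\Omega_T}\frac{|\dot W|_\Lambda}{\varpi},\qquad
   \|f\|=\sup_{\Omega_T}\frac{|f|_\Lambda}{\varpi}. \]
We linearize at functions $X,Y$ that are holomorphic on $\Omega_{T+\mu}$, are real for real $t$ and $\zeta$, and satisfy
\begin{equation}\label{eq:small}
 \jet X+\jet Y\leq\epsilon_2(\mu+e^{t'/2})\qquad\text{on }\Omega_{T+\mu}.
\end{equation}
This implies
\begin{equation}\label{eq:imag}
 |\Im\cf|\leq C\epsilon_2\nu\qquad\text{on }\Omega_T.
\end{equation}
For $|\vartheta|\geq1$ this is clear. Otherwise take $|t''|\leq\pi$ and move $(t'',\vartheta)$ linearly to $0$.
By \eqref{eq:Theta} the path stays in $\Omega_{T+\mu}$, so $|\Im\cf|\leq C\epsilon_2(\mu+e^{t'/2})(|t''|+|\vartheta|)$.
Now use $|t''|\leq\pi\mu(4-t')$.

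By Cauchy's estimate, $|\dot b^{(j)}|\leq C|\tau|^{j-1}e^{\Phi(t,0)}\|\dot Y\|$. So \eqref{eq:Lb} gives
\begin{equation}\label{eq:bterm}
 |\Lc^b\dot b|_\Lambda\leq C\mathcal R\varpi\|\dot Y\| .
\end{equation}
Together with Lemma \ref{lem:slow} and Cauchy's estimates for $\dot W$, this shows that $\Lc$ is a bounded operator.

We also need a version for a \emph{single mode}, by which we mean a function proportional to $e^{jt}$ with $j\geq\lambda$.
Such a function is measured at $t=0$, with $F(\Theta)$ replaced by $j\Theta$ and the supremum taken over all $\zeta\in\C$.
For small $\delta\geq0$ we allow $\beta$ to be replaced by $\beta-\delta$, and $\Phi$ by $\Phi+\delta|r|\cosh\vartheta$.

\begin{theorem}\label{th:apriori}
If $\epsilon_2$ and $\mu$ are sufficiently small, then \eqref{eq:small} implies
\[ \|\dot Y\|\leq\mu^{-N-1}\|\Lc\dot Y\|\qquad\text{whenever }\|\dot Y\|<\infty. \]
The same estimate holds for $\Lc_\theta$ on single modes, for all $\theta\in[0,1]$ and all small $\delta\geq0$.
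\end{theorem}
\begin{proof}
Suppose not. Then there is a sequence of counterexamples with $\epsilon_2\to0$, $\mu\to0$, $\|\dot Y\|=1$ and $\|f\|\leq\mu^{N+1}$, where $f=\Lc\dot Y$.
We suppress the index and pass to subsequences freely.
There are points $(t_0,r_0)$ with $|\dot W|_\Lambda\geq\varpi/3$, or points $t_0$ with $|\tau\dot b|\geq e^{\Phi(t_0,0)}/3$.
In the second case we take $r_0=1/\tau(t_0)$.

1. Suppose $\Lambda\to\infty$ at these points. By Lemma \ref{lem:slow}(b) we are then in the first case.
On the bidisc of Lemma \ref{lem:slow}(a), the function
\[ \dot W\exp\big(-\sigma(t-t_0)/r_0-a(\zeta-\zeta_0)\big) \]
is bounded by $C\varpi(t_0,r_0)$ in the norm $|\cdot|_\Lambda$. By Cauchy's estimates,
$|\Lc^W\dot W-\Kc(\sigma,a)\dot W|_\Lambda\leq C\varpi/L$ at the center.
Lemmas \ref{lem:symbol} and \ref{lem:good}, with \eqref{eq:imag} and \eqref{eq:bterm}, yield
\[ 1\leq C\nu^{-N}\big(\|f\|+L^{-1}+\mathcal R\big). \]
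If $|r_0|\leq r_*$, then $\nu\geq c$ and $L\to\infty$. If $|r_0|\geq r_*$, then $\nu\geq c\mu$ and $L\geq\lambda^{1/16}\geq\mu^{-N-1}$ for large $P$.
So in both cases Lemma \ref{lem:symbol} does apply, and by Lemma \ref{lem:slow}(c) the right-hand side tends to $0$. This is a contradiction.

2. Hence $|\tau r_0|\cosh\vartheta_0$ is bounded, where $\tau=\tau(t_0)$. Consider
\[ \tilde W(\zeta)=e^{-\Phi(t_0,0)}|\tau r_0|^{-\beta}\dot W(t_0,r_0e^\zeta),\qquad\tilde b=e^{-\Phi(t_0,0)}\tau\dot b(t_0). \]
By Lemma \ref{lem:slow}(b), on compact subsets of $\C$ we have
\begin{equation}\label{eq:limit}
 |\tilde W|_\Lambda\leq(1+o(1))\exp(\beta\Re\zeta+|\tau|d).
\end{equation}
The same lemma and Cauchy's estimates in $t$ show that $\tau^{-1}\partial_t$ acts on $\dot W$ and $\dot b$ as the identity,
up to errors that are $o(1)$ after this normalization.
By the theorems of Montel and Arzel\`a--Ascoli, $\tilde W$ converges locally uniformly to an entire function.
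The convergence is in $C^2$ for $\varphi$, in $C^1$ for $\rho,w$ and in $C^0$ for $u$. We may also assume that $\tilde b$ converges.

2a. Suppose $|\tau r_0|\geq c$. Then $\vartheta_0$ is bounded. Add to the limit the tip expansion that belongs to $\lim\tilde b$.
In the variable $\tau r$, the sum solves \eqref{eq:out}--\eqref{eq:shock} with growth rate $1$.
On the ray $\vartheta=-\alpha$, where $\tau r>0$, we have $|\tau|d\to A\delta_1|\tau r|$.
So by \eqref{eq:limit} and Cauchy's estimates, Lemma \ref{lem:tip}(b) applies on this ray.
Hence $\tilde b\to0$, and the limit of $\tilde W$ vanishes on the ray, hence everywhere. This disposes of the second case.

2b. Suppose $\tau r_0\to0$. By \eqref{eq:Lb} the normalized contribution of $\dot b$ to the equations is
$O(|\tau|^{1-\beta}+|\tau r_0|^{2-\beta})$, which tends to $0$. So the limit solves \eqref{eq:out}--\eqref{eq:shock} with growth rate $0$.
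By \eqref{eq:limit} it is bounded by $C\exp(\beta\Re\zeta+Ce^{\Re\zeta\pm\Im\zeta})$, for one of the two signs.

The potential $e^\zeta\varphi$ is harmonic and satisfies homogeneous Neumann conditions.
So each of its cosine coefficients in $\eta$ is a linear combination of $e^{\pm k\pi\zeta/\omega}$, or of $1$ and $\zeta$.
It is $O(e^{(1+\beta)\Re\zeta})$ on the whole line $\Re\zeta\pm\Im\zeta=0$. Since $0<1+\beta<\pi/\omega$, it vanishes.
The other components vanish for real $\zeta$ by Lemma \ref{lem:tip}(a), hence everywhere.

3. It remains to show that $\tilde W(0)\to0$ in the full norm. Here $\rho,u,w,\varphi$ denote the components of $\tilde W$.
By the $\vec e$-component of the momentum equation, $B=Mu+\rho$ satisfies
\begin{equation}\label{eq:transport}
 \big(\tau r/M+\partial_\zeta-\eta\partial_\eta\big)B=\tau r\rho/M+o(1).
\end{equation}
The right-hand side tends to $0$ in $C^1$, and $B|_{\eta=1}\to0$, locally uniformly in $\zeta$.
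Integrate along the characteristics $\eta e^\zeta=\text{const}$ over a real interval $[-l,0]$. This gives
\[ \limsup|B(0)|_{C^1}\leq Ce^l\limsup|B(-l)|_{C^1}\leq Ce^{(1-\beta)l}. \]
Let $l\to\infty$. The same argument works at every $\zeta$, so $u$ and its $\zeta$-derivatives tend to $0$ in $C^1$.
The interior equations can be solved for $\eta u_\eta$, $\rho_\eta$, $w_\eta$ and $\varphi_{\eta\eta}$. So these tend to $0$ in $C^1$ as well.
Hence $|\tilde W(0)|_\Lambda\to0$, which contradicts the choice of $(t_0,r_0)$.

For single modes the proof is the same, with $t_0=0$ and $\partial_t=\tau=j$.
It uses the last statements of Lemmas \ref{lem:symbol} and \ref{lem:good}.
The modification by $\delta$ changes $a$ only by $O(\Lambda/\lambda)$.
\end{proof}

\section{Solvability}\label{sec:solve}

\begin{theorem}\label{th:solve}
Under the assumptions of Theorem \ref{th:apriori}, $\Lc$ is onto.
\end{theorem}
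\begin{proof}
In this proof constants may depend on all parameters.
The linearizations at $(sX,sY)$, $0\leq s\leq1$, satisfy Theorem \ref{th:apriori} and depend continuously on $s$.
By the method of continuity it is enough to treat $\Lc_1$.

1. On single modes $\Lc_0$ is onto, by Lemma \ref{lem:decoupled} in the Appendix. By the method of continuity in $\theta$, so is $\Lc_1$.

2. Let $\|f\|<\infty$. For fixed $r$, $f$ is a holomorphic function of $z=e^t$ on a domain that is star-shaped about $0$.
It vanishes to order $\lambda$ at $0$. Let $f_j(r)z^j$ be the terms of its Taylor series.
We have $\Theta(t,r)=t'+\Theta(0,r)+O(1)$. So Cauchy's formula on a curve $\{\Theta=T''\}$, $T''<T$, shows that
each term has finite norm as a single mode.
By step 1 it is the image of a single mode. Since $j\geq\lambda$, that mode has finite norm on every $\Omega_{T'}$.

3. By Runge's theorem there are polynomials $\Pi_k(x)$ that converge to $(1-x)^{-1}$, locally uniformly on $\C\setminus[1,\infty[$. Put
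\[ f^{(k)}(z,r)=\frac1{2\pi i}\oint_{\Theta=T''}f(\tilde z,r)\,(z/\tilde z)^\lambda\,\Pi_k(z/\tilde z)\,\frac{d\tilde z}{\tilde z}. \]
This is a finite linear combination of the $f_jz^j$. Let $T'<T''$. Since $\nabla_t\Theta$ is bounded, $z/\tilde z$
stays in a fixed compact subset of $\C\setminus[1,\infty[$ when $(t,r)\in\Omega_{T'}$.
Hence $f^{(k)}\to f$ in the norm that belongs to $T'$.
By Theorem \ref{th:apriori} the corresponding solutions converge to a solution on $\Omega_{T'}$.
The norm of $f$ does not increase when $T$ decreases, so this solution has norm at most $\mu^{-N-1}\|f\|$.
It is unique, so we may let $T'\uparrow T$.
\end{proof}

For the iteration we use the simpler norms
\[ [Y]_T=\sup_{\Omega_T}e^{-\lambda\Theta}\Lambda_0^{10}\jet Y,\qquad[f]_T=\sup_{\Omega_T}e^{-\lambda\Theta}\Lambda_0^{20}\hat r^{-\beta}|f|_1 . \]
Clearly $\|f\|\leq[f]_T$. On $\Omega_{T-\mu/2}$ we have $\Phi\leq\lambda\Theta+\lambda^{1/2}\log(4/\mu)$, $|\tau|\leq\lambda^2$ and $\Lambda\leq\lambda^2\Lambda_0$.
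Moreover $|W|_1\leq\Lambda^2|W|_\Lambda$. We apply Cauchy's estimates with radii $\lambda^{-2}$ in $t$ and $\lambda^{-2}\Lambda_0^{-1}$ in $\zeta$.
Altogether at most nine powers of $\Lambda_0$ are lost. So the solution of $\Lc\dot Y=f$ satisfies
\begin{equation}\label{eq:tame}
 [\dot Y]_{T-\mu}\leq\exp(\lambda^{3/4})\,[f]_T .
\end{equation}
By uniqueness, it is real at real points if $f$ is.

\section{Nonlinear problem}\label{sec:newton}

\subsection{Iteration}

Fix $s$ with $1<s<1+1/(2P)$, and fix $\delta\in{]0,1[}$. Let $X$ be of Gevrey class $s$, with support in $[0,2]$.
For a large integer $\lambda_0$ put
\[ \lambda_n=2^n\lambda_0,\qquad\mu_n=\lambda_n^{-1/(2P)},\qquad T_{-1}=3,\qquad T_n=T_{n-1}-3\mu_n>2 . \]
Let $\Theta_n$ belong to $\mu_n$. By \eqref{eq:Theta}, $\Theta_{n-1}\leq\Theta_n+\mu_n$.
Let $[\cdot]_n$ be the norm with parameters $\mu_n,\lambda_n,T_n$.
For small $\epsilon$, Lemma \ref{lem:gevrey} in the Appendix provides approximations $X_n$ of $\epsilon X$, with $X_{-1}=0$, such that on $\{\Theta_n<3\}$
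\begin{equation}\label{eq:Xn}
 \Lambda_0^{20}\jet{X_n-X_{n-1}}\leq e^{\lambda_n(\Theta_n-5)},\qquad\Lambda_0^{20}\jet{X_n}\leq e^{\lambda_n(\Theta_n+\delta)} .
\end{equation}
Let $Y_{-1}=0$. With $\Lc=\partial_Y\F(X_n,Y_{n-1})$, define $Y_n$ on $\{\Theta_n<T_n+\mu_n\}$ by
\begin{equation}\label{eq:newton}
 \Lc(Y_n-Y_{n-1})=-\F(X_n,Y_{n-1}).
\end{equation}

\begin{lemma}\label{lem:newton}
If $\lambda_0$ is large, then all $Y_n$ are defined, and
\[ [Y_n-Y_{n-1}]_n\leq e^{-4\lambda_n},\qquad[Y_n]_n\leq e^{2\delta\lambda_n}. \]
\end{lemma}
\begin{proof}
We use induction on $n$.

1. First we check \eqref{eq:small}. The $k$th increments of $X$ and $Y$ are bounded by $e^{\lambda_k(\Theta_k-4)}$, and $\Theta_k<3$.
If $\mu_k\leq2\mu_n$, this bound is at most $e^{-\lambda_k}\leq\mu_ne^{-\lambda_k/2}$.
If $\mu_k\geq2\mu_n$, then \eqref{eq:Theta} gives $\Theta_k\leq t'/2+2$ on $\{\Theta_n<3\}$, so the bound is at most $e^{-\lambda_k}e^{t'/2}$.
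Summing over $k$ gives \eqref{eq:small}. Hence \eqref{eq:tame} is available.

2. Let $d_n=[Y_n-Y_{n-1}]_n$. By \eqref{eq:F} and the previous step of the iteration,
\[ |\F(X_n,Y_{n-1})|_1\leq C\hat r^\beta\big(\jet{Y_{n-1}-Y_{n-2}}^2+\jet{X_n-X_{n-1}}\big). \]
(For $n=0$ the first term is absent.) Since $\lambda_n=2\lambda_{n-1}$, \eqref{eq:tame} gives
\[ d_n\leq C\exp(\lambda_n^{3/4})\big(e^{\lambda_n\mu_n}d_{n-1}^2+e^{-5\lambda_n}\big). \]
Therefore $\lambda_n^{-1}\log d_n\leq-5+\sum_{k\leq n}(2\lambda_k^{-1/4}+\mu_k)$. The sum is less than $\delta$ if $\lambda_0$ is large.

3. Equation \eqref{eq:newton} can also be written as $\Lc Y_n=\Lc Y_{n-1}-\F(X_n,Y_{n-1})$.
By \eqref{eq:F} the right-hand side is bounded by $C\hat r^\beta(\jet{Y_{n-1}}^2+\jet{X_n})$.
So this equation has a solution of finite norm $\|\cdot\|$ with parameters $\mu_n,\lambda_n$.
That solution and, by induction, $Y_n$ both have finite norm with parameters $\mu_n,\lambda_{n-1}$ and any smaller $T$.
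By Theorem \ref{th:apriori} they coincide. Hence
\[ [Y_n]_n\leq C\exp(\lambda_n^{3/4})\big(e^{\lambda_n\mu_n}[Y_{n-1}]_{n-1}^2+e^{\delta\lambda_n}\big), \]
and the second estimate follows as in step 2.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}

Equation \eqref{eq:euler} and $\Ub$ are invariant under dilation of $(t,x,y)$ and translation of $t$.
So we may assume that $X$ is supported in $[0,2]$, and that the time interval is contained in $]-\infty,2[$ and starts at $t=-3\delta$ for some $\delta\in{]0,1[}$.

At real points $\Theta_n=t+O(\mu_n^9)$. By the first estimate of Lemma \ref{lem:newton}, $Y_n$ converges uniformly for $t<2$ and $r>0$,
with all derivatives that occur in $\jet\cdot$. The limit $Y$ is small and satisfies $\F(\epsilon X,Y)=0$.
By the second estimate, $Y=0$ for $t<-2\delta$. So the flow equals $\Ub$ at the initial time.

The coordinate maps are small Lipschitz perturbations of the identity on the unperturbed sectors. Hence they are injective, and
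the shock and the contact meet each other and the axis only in $(\epsilon X(t),0)$.
Near that point the flow differs from the Taylor polynomials of Section \ref{sec:taylor} by terms of size $O(r^\beta)$ with gradient $O(r^{\beta-1})$.
Since $\beta>1$, density and velocity are $C^1$ up to the boundary of each region, and the fronts are $C^2$.
We extend the flow to $y<0$ by reflection. It is $C^1$ across the axis, because $\phi_y=0$ there.

The Euler equations hold classically in the four regions. The Rankine--Hugoniot conditions hold on the fronts.
The shocks are compressive, being close to those of $\Ub$, and the contacts produce no energy.
The flow is bounded, so the path of the tip contributes nothing to the weak formulation. Hence it is an entropy solution. \qed

\section{Appendix}

\subsection{The decoupled problem}

\begin{lemma}\label{lem:decoupled}
$\Lc_0$ is onto on single modes.
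\end{lemma}
\begin{proof}
Fix $\mu$ and $j$; constants may depend on them. Call an entire function of $\zeta$ \emph{moderate} if, for every small $\delta>0$, it is
\[ O\big(|r|^{\beta-\delta}e^{A_\delta|r|}\big),\qquad A_\delta(\vartheta)=jA\mu^{-1}|\sinh\vartheta|+\delta\cosh\vartheta . \]
By \eqref{eq:Theta} the right-hand side $f$ is moderate. By Cauchy's estimate on discs of radius $1/\Lambda_0$, the class is invariant under $\partial_\zeta$.
It is also invariant under multiplication by $r$, and polynomial factors in $\vartheta$ can be absorbed.

It is enough to find a solution with moderate $\dot W$. Such a solution has finite modified norm for every $\delta>0$,
and we can let $\delta\downarrow0$ in Theorem \ref{th:apriori}.
Boundary data can be removed by subtracting polynomials in $\eta$ with moderate coefficients.
On the ray $\arg r=\vartheta$, in the variable $|r|$, we then have \eqref{eq:out}--\eqref{eq:shock} with sources, where $\tau=je^{i\vartheta}$ and $\theta=0$.

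1. The outer problem has $p=0$ on the contact and does not involve $\phi$.
It is hyperbolic in two variables, with $|r|$ as time. For sources that vanish near $r=0$ it is solved by the method of characteristics.
Apply Lemma \ref{lem:energy} with $k=|r|^{-2(\beta-\delta)-1}e^{-2A_\delta|r|}$.
This is allowed because either $|\vartheta|\leq\delta_*$ or, $\mu$ being small, $\delta_*A_\delta\geq j$.
With $f$ normalized as in Section \ref{sec:coord}, it gives
\[ \iint k|(p,\vec v)|^2\,d|r|\,d\eta\leq C\iint k|f|^2\,d|r|\,d\eta . \]
So there is a unique solution for every moderate source.
If $\tau$ is replaced by $\tau e^s$ and $f(r)$ by $f(e^sr)$, the solution depends holomorphically on $s$, and for real $s$ it is a dilate of the original one.
Hence the solutions on the rays form an entire function of $\zeta$. By the mean value property it is moderate with values in $L^2(d\eta)$.

Integrating the equations for $h$ and $g$ from $r=0$ shows that $H$ and $G$ are moderate. Indeed their kernels are bounded if
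$|\vartheta|\leq\pi/2$, and otherwise grow at a rate less than $A_\delta$.
We now use in turn the equations for $\rho_\eta,w_\eta$ and the transport equation \eqref{eq:transport}, integrated from $r=0$.
We obtain $\rho,w\in C^0$, $u\in C^0$, $\rho,w\in C^1$, $u\in C^1$ (because $\beta-\delta>1$), and finally $\rho,w\in C^2$ and $\eta u_\eta\in C^1$.
All these bounds are moderate.

2. With $H$ known, the inner problem reduces to $\Delta\phi-\tau^2\phi=\tilde f/r$ with homogeneous Neumann conditions and moderate $\tilde f$.
For small $|\vartheta|$ and $\delta$ we have $A_\delta<j/2$. Then the Lax--Milgram lemma gives a unique solution with $e^{-A_\delta|r|}\phi\in H^1$.
It is holomorphic in $\zeta$, as in step 1.
The exponents of the Neumann problem at the corner are $k\pi/\omega$, and none lies in $]0,1+\beta]$.
So by the corner expansion \cite{kondratiev}, which here is the cosine series in $\eta$,
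\[ \phi=\dot b\,\big(\chi+e^{-r}j^2r^2/4\big)+r\varphi, \]
where $\dot b$ is a constant and $\varphi$ is moderate in $H^1(d\eta)$ for small $|\vartheta|$. The first term is the tip expansion of $\Lc_0$.

We continue $\tilde\phi=r\varphi$ to all $\vartheta$ by Lewy's method \cite{lewy}. For fixed $|r|$ replace $\partial_\zeta$ by $-i\partial_\vartheta$.
The equation becomes the wave equation
\[ \tilde\phi_{\vartheta\vartheta}-\omega^{-2}\tilde\phi_{\eta\eta}+j^2r^2\tilde\phi=r\cdot(\text{moderate}), \]
with Neumann conditions and Cauchy data at $\vartheta=0$.
Its propagator over an interval of length $l$ is bounded by $C(1+l)e^{Cj|r|l}$. Since $\mu$ is small, $\varphi$ is moderate for all $\vartheta$.
The function $\partial_{\bar\zeta}\tilde\phi$ solves the homogeneous problem with zero data, so $\varphi$ is entire.
The equation then shows that $\varphi$ is moderate in $C^3$.
\end{proof}

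\subsection{Approximation of the path}

\begin{lemma}\label{lem:gevrey}
In the setting of Section \ref{sec:newton}, for small $\epsilon$ there are entire $2\pi i$-periodic functions $X_n$ that satisfy \eqref{eq:Xn},
are real on $\R$, and converge to $\epsilon X$ on $]-\infty,2]$.
\end{lemma}
\begin{proof}
By linearity it is enough to take $\epsilon=1$ and to prove \eqref{eq:Xn} up to a constant factor.
Let $g_n(z)=z^{-2\lambda_n}X(\log z)$, which is supported in $[1,e^2]$.
By the Gevrey bounds, $|\hat g_n(\xi)|\leq C4^{\lambda_n}\exp(-c|\xi|^{1/s})$.
Let $\tilde g_n$ be obtained by restricting $\hat g_n$ to $|\xi|\leq R_n=\delta\lambda_n/(200\mu_n)$. Put
\[ X_n=z^{2\lambda_n}\tilde g_n(z),\qquad z=e^t . \]
Our choice of $s$ gives $R_n^{1/s}/\lambda_n\to\infty$. Hence $X_n\to X$ on $]-\infty,2]$.

Let $\Theta_n(t,0)\leq3.1$. Then $|z|\leq25$ and $R_n|\Im z|\leq\frac14\delta\lambda_n(E+1)$.
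We have $X_n-X_{n-1}=z^{\lambda_n}k_n$, where $k_n=z^{\lambda_n}\tilde g_n-\tilde g_{n-1}$ has exponential type $R_n$.
Since $z^{\lambda_n}g_n=g_{n-1}$,
\[ |k_n(z)|\leq C^{\lambda_n}(1+|z|)^{\lambda_n}\exp(-cR_n^{1/s})\qquad\text{for real }z . \]
We apply the Phragm\'en--Lindel\"of theorem to $k_n/(z\pm i)^{\lambda_n}$ in the upper and lower half-plane, and get
\[ |X_n-X_{n-1}|\leq C^{\lambda_n}\exp(-cR_n^{1/s})e^{\lambda_n\Theta_n(t,0)}\leq Ce^{\lambda_n(\Theta_n(t,0)-6)} . \]
Summation gives $|X_n|\leq C$. If $\Theta_n(t,0)\leq0$, then $|z|\leq1$ and $|X_n|\leq C|z|^{\lambda_n}R_ne^{R_n|\Im z|}$.
So for either sign of $\Theta_n(t,0)$ we have $|X_n|\leq Ce^{\lambda_n(\Theta_n(t,0)+\delta/2)}$.

By Cauchy's estimates, derivatives cost only powers of $\lambda_n$.
Finally, $\Lambda_0^{20}\ef(r)\leq Ce^{\lambda_n(\Theta_n(t,r)-\Theta_n(t,0))}$ by \eqref{eq:Theta}.
\end{proof}

\end{document}
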